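\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}

\title{Large Margin Does Not Imply Small Sign-Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sign matrix can be realized by points and half-spaces. The least dimension of a realization is its sign-rank, and the largest clearance between the points and the hyperplanes is its margin. The margin is bounded away from zero exactly when the matrix has constant randomized communication complexity.

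Linial, Mendelson, Schechtman and Shraibman asked whether the sign-rank is bounded by a function of the margin. We show that it is not, by constructing total sign matrices with constant margin and arbitrarily large sign-rank. The matrices have one-way protocols of constant cost with one-sided error, and they are not even Boolean combinations of boundedly many matrices of bounded sign-rank. Thus some hereditary graph family has constant randomized communication complexity, and hence an efficient implicit representation, but is not semi-algebraic.
\end{abstract}

\section{Introduction}

Realizations of sign matrices by points and half-spaces entered communication complexity through the work of Paturi and Simon~\cite{PS86}. Let $M$ be a matrix with entries in $\{-1,+1\}$. A \emph{realization} of $M$ assigns a vector $u_x$ to every row and a vector $v_y$ to every column, so that $M(x,y)\langle u_x,v_y\rangle>0$ for all $x$ and $y$. The \emph{sign-rank} of $M$ is the least dimension in which a realization exists. The \emph{margin} of $M$ is the largest value of $\min_{x,y}|\langle u_x,v_y\rangle|$ over realizations by vectors of norm at most $1$, in any dimension.

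Both parameters measure communication. The logarithm of the sign-rank is, up to an additive constant, the unbounded-error communication complexity~\cite{PS86}. A family of matrices has margin $\Omega(1)$ if and only if its public-coin bounded-error communication complexity is $O(1)$~\cite{LS09}. We say that such a family has \emph{constant cost}.

\begin{example}
The Equality matrix has $M(x,y)=+1$ exactly when $x=y$, where $x,y\in[N]$. The expression $\langle e_x,e_y\rangle-\frac12$ gives a realization with margin $\frac13$, and the expression $\frac12-(x-y)^2$ gives a realization in dimension $3$.
\end{example}

The two notions are also two basic sources of hereditary graph families with only $2^{O(N\log N)}$ graphs on $N$ vertices. A family is \emph{semi-algebraic} if, for some $k$, the vertices of each of its graphs can be placed in $\R^k$ so that adjacency is determined by the signs of $k$ polynomials of degree at most $k$ in the coordinates of the two vertices. Such families satisfy this bound by Warren's theorem~\cite{War68}. Constant-cost families satisfy it because they have \emph{efficient implicit representations}, that is, vertex labels of $O(\log N)$ bits from which adjacency can be decoded~\cite{HWZ22}.

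Hatami and Hatami~\cite{HH22} showed that the bound on the number of graphs does not by itself give an efficient implicit representation, and they pointed to the characterization of constant-cost families as a closely related problem. A first question about such a characterization is whether these families can always be described by geometry in a fixed dimension.

\begin{problem}[Linial, Mendelson, Schechtman and Shraibman~\cite{LMSS07}]\label{prob}
Is the sign-rank of a sign matrix bounded by a function of its margin? Equivalently, does every constant-cost family have bounded sign-rank?
\end{problem}

A random projection shows that an $N\times N$ matrix of margin $\gamma$ has sign-rank $O(\gamma^{-2}\log N)$~\cite{AV06}, so the issue is the dependence on $N$. The problem has been studied in~\cite{HHPTZ22,HHM23,HZ24,GHIS25}; see also the survey~\cite{HH24}. Hatami, Hosseini and Meng~\cite{HHM23} gave a negative answer for \emph{partial} matrices, using the Borsuk--Ulam theorem. For total matrices, the adjacency matrix of the hypercube was conjectured to be a counter-example~\cite{HHPTZ22}. However, G\"o\"os, Harms, Imbach and Sokolov~\cite{GHIS25} proved that it has bounded sign-rank, as does $k$-Hamming Distance for every fixed $k$.

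We answer Problem~\ref{prob} in the negative. Our lower bound applies to a more permissive parameter. Say that $M$ has \emph{sign-complexity} at most $d$ if there is a map $F$ from the rows to $\R^d$, and there are $d$ linear forms for every column $y$, such that $M(x,y)$ is determined by $y$ and by the signs (in $\{-,0,+\}$) of these forms at $F(x)$. The sign-complexity is at most the sign-rank. Moreover, an entrywise Boolean combination of matrices has sign-complexity at most the sum of their sign-complexities.

\begin{theorem}[Main Theorem]\label{thm:main}
For every $d$, there is a sign matrix $M$ with the following properties.
\begin{enumerate}
\item[(i)] The margin of $M$ is at least $2^{-63}$. Moreover, $M$ has a one-way public-coin protocol with one-sided error whose cost is an absolute constant.
\item[(ii)] The sign-complexity of $M$, and hence its sign-rank, is larger than $d$.
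\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
There is a hereditary graph family that has constant cost and an efficient implicit representation, but is not semi-algebraic.
\end{corollary}

The standard lower bounds on sign-rank cannot prove Theorem~\ref{thm:main}. The VC dimension and Forster's bound~\cite{For02} are controlled by the margin. The remaining method, the absence of large monochromatic rectangles~\cite{APPRS05}, fails for constant-cost matrices with one-sided error~\cite{HHH23}. See~\cite{HHPTZ22} for a comparison of the three methods.

\paragraph{Proof overview.}
We construct a linear code $C$ and subcodes $L_{ij}$, indexed by the pairs in $[n]$, with two properties. First, $L_{ij}$ consists of the codewords that vanish on a set $T_{ij}$ of positions, and every other codeword is nonzero on a constant fraction of $T_{ij}$. Second, the ten subcodes indexed by the pairs inside any five indices together span $C$. Alice holds $x\in C^m$, Bob holds a coset of some $L_{ij}^m$, and they must decide whether $x$ lies in the coset. By the first property, it is enough to compare hashes at a few random positions.

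Suppose that this problem has a realization in $\R^d$. For each pair $ij$, we extract a function $h_{ij}:C\to[0,1]$ that is far from constant but almost invariant under translation by $L_{ij}$. The function is the probability that Alice's point lies in a suitable simplicial cone, given one letter of $x$. Its invariance comes from a counting argument: $m$ cones cut $\R^d$ into only $m^{O(d)}$ pieces, so they cannot read $m$ independent letters. The Graham--Rothschild theorem lets us place all the functions $h_{ij}$ in one set whose covering numbers depend only on $d$. For large $n$, Ramsey's theorem then gives five indices whose ten functions nearly coincide. By the second property these functions are nearly constant, a contradiction.

The code is a Tanner code~\cite{Tan81} on the noisy hypercube, and its first property is proved by the argument of Sipser and Spielman~\cite{SS96}. Lemmas~\ref{lem:cover} and~\ref{lem:cut} adapt standard arguments of Dudley~\cite{Dud78} and Clarkson~\cite{Cla87}, and the latter lemma is close to the theorems on homogeneous pairs in~\cite{APPRS05,CS18}. Ramsey theory was used earlier to homogenize constant-cost reductions by Fang, Hambardzumyan, Harms and Hatami~\cite{FHHH24}.

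\section{Preliminary lemmas}

For real functions on a finite set, $\E h$ and $\|h\|$ denote the mean and the $L^2$ norm under the uniform distribution. If $\Sigma$ is a finite abelian group and $L$ is a subgroup, let $(E_Lh)(a)$ be the average of $h$ on $a+L$. The operators $E_L$ are orthogonal projections, and $E_LE_{L'}=E_{L+L'}$.

An \emph{embedding} is a map $\varphi:\Sigma^m\to\Sigma^{m'}$ such that each coordinate of $\varphi(x)$ is either a constant or one of the variables $x_1,\ldots,x_m$, and every variable occurs. A \emph{line} is an embedding of $\Sigma^1$. A line is \emph{axis-parallel} if its variable occurs only once. We use the following two classical theorems.

\begin{theorem}[Graham and Rothschild~\cite{GR71}]\label{thm:GR}
For every finite set $\Sigma$ and all positive integers $m$ and $c$, there is an $m'$ with the following property. For every $c$-coloring of the lines of $\Sigma^{m'}$, there is an embedding $\varphi:\Sigma^m\to\Sigma^{m'}$ such that the lines $\varphi\circ\ell$, for $\ell$ a line of $\Sigma^m$, all have the same color.
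\end{theorem}

\begin{theorem}[Small-set expansion, {\cite[Section 9.5]{OD14}}]\label{thm:SSE}
Let $0\le\epsilon\le\frac12$. Let $\omega\in\{0,1\}^n$ be uniform, and independently let $s\in\{0,1\}^n$ have independent coordinates, each equal to $1$ with probability $\epsilon$. Every set $U\subseteq\{0,1\}^n$ of density $\mu$ satisfies $\Pr[\omega\in U,\ \omega\oplus s\in U]\le\mu^{1/(1-\epsilon)}$.
\end{theorem}

A \emph{cell} in $\R^d$ is the set of all strictly positive combinations of some linearly independent vectors; the empty list gives the cell $\{0\}$. Every cell can be written as $\{\lambda_1,\ldots,\lambda_k>0,\ \lambda_{k+1}=\cdots=\lambda_d=0\}$ for some $k$ and some linear forms $\lambda_1,\ldots,\lambda_d$.

Recall that $s$ linear forms on $\R^d$ take at most $(2s+1)^d$ sign vectors. Indeed, the maximum number $g(s,d)$ satisfies $g(s,d)\le g(s-1,d)+2g(s-1,d-1)$. Applying this bound in $\R^d$ and in its dual gives two facts.
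\begin{enumerate}
\item[(F1)] For any $m$ cells, the points of $\R^d$ have at most $(2dm+1)^d$ different membership vectors.
\item[(F2)] For any $s$ points, the cells cut out at most $(d+1)(2s+1)^{d^2}$ different subsets.
\end{enumerate}
For a finite set $\Sigma$ and a map $f:\Sigma\to\R^d$, let $\cH(f)$ be the set of indicator functions of the sets $f^{-1}(\Delta)$, where $\Delta$ ranges over all cells.

\begin{lemma}\label{lem:cover}
For every $d$ and $\eta>0$, there is a number $J=J(d,\eta)$ such that, for every finite $\Sigma$ and every $f:\Sigma\to\R^d$, the convex hull of $\cH(f)$ can be covered by $J$ balls of radius $\eta$.
\end{lemma}

\begin{proof}
Let $H_1,\ldots,H_r$ be a maximal subfamily of $\cH(f)$ with pairwise distances larger than $\eta/2$. Any two of them differ on more than an $\eta^2/4$ fraction of $\Sigma$. Choose $s=\lceil 8\eta^{-2}\ln r\rceil$ independent uniform points of $\Sigma$. The probability that some two of the functions agree on all these points is at most $\binom r2e^{-s\eta^2/4}<1$. Hence (F2) gives $r\le(d+1)(2s+1)^{d^2}$, which bounds $r$ in terms of $d$ and $\eta$.

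By maximality, every convex combination of members of $\cH(f)$ is within $\eta/2$ of a convex combination of $H_1,\ldots,H_r$. Rounding the coefficients down to multiples of $\eta/(2r)$ moves it by at most $\eta/2$ and leaves at most $(2r/\eta+1)^r$ possibilities.
\end{proof}

\begin{lemma}\label{lem:cut}
For every $d$, there is an $\alpha=\alpha(d)>0$ with the following property. Let $(X,A)$ be a finitely supported random pair, where $X\in\R^d$ and $A$ is uniform on a set $\cA$ of size at least $2$. Suppose that for each $b\in\cA$, there are $d$ linear forms whose signs at $X$ determine whether $A=b$. Then there is a cell $\Delta$ with $\Pr[X\in\Delta]\ge\alpha$ such that the set
\[
K(\Delta)=\{a\in\cA:\ \Pr[X\in\Delta,\ A=a]>0\}
\]
has size at most $|\cA|/2$.
\end{lemma}

\begin{proof}
Choose $k=k(d)$ so large that $R=(2(dk+d)^{d-1}+1)^d$ is less than $2^{k-d^2}$, and set $\alpha=1/R$. Sample $b_1,\ldots,b_k\in\cA$ independently and uniformly. List their $dk$ linear forms, followed by the $d$ coordinate forms.

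Call a unit vector a \emph{ray} if it spans the common kernel of $d-1$ listed forms. A ray is specified by $d-1$ places in the list and by the sign of its first nonzero coordinate. A \emph{candidate} is a cell generated by rays. Thus every candidate is specified by one of at most $R$ descriptions, and the cell that a description specifies, if any, depends on at most $d^2$ of the samples. Call a candidate \emph{homogeneous} if each listed form has constant sign on it.

The homogeneous candidates cover $\R^d$. To see this, fix $\xi\in\R^d$, and let $P$ be the cone of points at which each listed form either vanishes or has the same sign as at $\xi$. This polyhedral cone contains no one-dimensional subspace, because the coordinate forms are listed. By Carath\'eodory's theorem, $\xi$ is a strictly positive combination of linearly independent extreme rays of $P$, and these are rays in the above sense. Each listed form is nonnegative throughout $P$ or nonpositive throughout $P$. It therefore has the same sign at all strictly positive combinations of these rays.

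Call a candidate $\Delta$ \emph{bad} if it is homogeneous and $|K(\Delta)|>|\cA|/2$. If $\Delta$ is bad, then no $b_i$ lies in $K(\Delta)$. Otherwise, homogeneity would make $X\in\Delta$ imply $A=b_i$, giving $|K(\Delta)|=1\le|\cA|/2$. Now fix a description and condition on the samples it involves. This determines $\Delta$. If $|K(\Delta)|>|\cA|/2$, then the other samples all miss $K(\Delta)$ with probability at most $2^{-(k-d^2)}$. By a union bound over the $R$ descriptions, some choice of the samples has no bad candidate. For this choice, at most $R$ homogeneous candidates cover $\R^d$, and one of them contains $X$ with probability at least $1/R$.
\end{proof}

The next lemma is the main step of the lower bound. Say that a map $F:\Sigma^m\to\R^d$ \emph{recognizes} a set $Q\subseteq\Sigma^m$ if there are $d$ linear forms whose signs at $F(x)$ determine whether $x\in Q$.

\begin{lemma}\label{lem:inv}
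For every $d$ and $\eta>0$, there is an $m=m(d,\eta)$ with the following property. Let $\Sigma$ be a finite abelian group, let $L$ be a proper subgroup, and suppose that $F:\Sigma^m\to\R^d$ recognizes every coset of $L^m$. Then there is a function $h:\Sigma\to[0,1]$ in the convex hull of $\bigcup_\ell\cH(F\circ\ell)$, where $\ell$ ranges over the axis-parallel lines of $\Sigma^m$, such that
\[
\|h-E_Lh\|\le\eta\qquad\text{and}\qquad\|h-\E h\|>\alpha(d)/2.
\]
\end{lemma}

\begin{proof}
Choose $m$ so that $P=(2dm+1)^d$ satisfies $\sqrt{2\ln P/m}\le\eta^2$. Let $x$ be uniform in $\Sigma^m$, and put $y_t=x_t+L\in\Sigma/L$. Write $y=(y_1,\ldots,y_m)$, and write $y_{-t}$ for $y$ with its $t$th entry removed.

Fix $t$ and condition on $y_{-t}$. The variable $y_t$ is uniform in $\Sigma/L$, and each event $y_t=b$ says that $x$ lies in a particular coset of $L^m$. So Lemma~\ref{lem:cut} applies to the pair $(F(x),y_t)$. It gives a cell $\Delta_t$, which depends only on $t$ and $y_{-t}$. Define
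\[
Z_t=\mathbf 1[F(x)\in\Delta_t]\qquad\text{and}\qquad h_t(a)=\Pr[Z_t=1\mid y_{-t},\ x_t=a].
\]
The function $h_t$ also depends only on $t$ and $y_{-t}$. It is an average, over the letters of $x$ other than $x_t$, of members of $\cH(F\circ\ell)$ for lines $\ell$ in direction $t$. By the choice of $\Delta_t$, we have $\E h_t\ge\alpha$, and $h_t$ vanishes on at least half of $\Sigma$. Hence $\|h_t-\E h_t\|\ge\alpha/\sqrt2>\alpha/2$.

It remains to find $t$ and $y_{-t}$ for which $h_t$ is almost invariant. Put
\[
w_t=h_t(x_t)-(E_Lh_t)(x_t),
\]
and condition on all of $y$. The letters $x_t$ are now independent and uniform in their cosets, and the functions $h_t$ are fixed. So the $w_t$ are independent, have mean zero, and lie in $[-1,1]$. Since $\E[Z_t\mid y,x_t]=h_t(x_t)$, and since $(E_Lh_t)(x_t)$ is determined by $y$, we have
\[
\E[Z_tw_t\mid y]=\E[h_t(x_t)w_t\mid y]=\E[w_t^2\mid y].
\]
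The cells $\Delta_1,\ldots,\Delta_m$ are fixed as well. By (F1), the vector $(Z_1,\ldots,Z_m)$ lies in a set $\mathcal Z\subseteq\{0,1\}^m$ of size at most $P$ that depends only on $y$. Therefore
\[
\sum_{t=1}^m\E[w_t^2\mid y]\le\E\Big[\max_{z\in\mathcal Z}\sum_{t=1}^mz_tw_t\ \Big|\ y\Big]\le\sqrt{2m\ln P}.
\]
The last step is the usual maximal inequality, which applies because each of the sums $S=\sum_tz_tw_t$ satisfies $\E[e^{\theta S}\mid y]\le e^{\theta^2m/2}$ by Hoeffding's lemma. Averaging over $y$ gives
\[
\frac1m\sum_{t=1}^m\E_{y_{-t}}\|h_t-E_Lh_t\|^2\le\sqrt{2\ln P/m}\le\eta^2,
\]
so a suitable choice of $t$ and $y_{-t}$ exists.
\end{proof}

\section{Construction of counter-examples}

We first build the code. Fix $n\ge5$. Let $S$ be the list, with repetitions, of the $r=2^{4n}$ coordinatewise products of four vectors in $\{0,1\}^n$. A uniformly random entry of $S$ has independent coordinates, each equal to $1$ with probability $1/16$.

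Define a bipartite multigraph on $V=\{0,1\}^n\times\{\mathrm{left},\mathrm{right}\}$ as follows. For every $\omega\in\{0,1\}^n$ and every entry $s$ of $S$, join $(\omega,\mathrm{left})$ to $(\omega\oplus s,\mathrm{right})$ by one red edge and one blue edge. Every vertex has $r$ edges of each color. Write $v(i)=\omega_i$ for a vertex $v=(\omega,\cdot)$, and for distinct $i,j\in[n]$ put
\[
T_{ij}=\{v\in V:\ v(i)\ne v(j)\}.
\]
For a five-element set $I\subseteq[n]$ and $\sigma\in\{0,1\}^I$, the \emph{block} $V_\sigma$ is the set of vertices with $v(i)=\sigma_i$ for all $i\in I$. Union bounds over two and over five coordinates of $s$ give the following.
\begin{enumerate}
\item[(G1)] We have $|T_{ij}|=|V|/2$, and each vertex of $T_{ij}$ has at most $r/4$ edges leaving $T_{ij}$.
\item[(G2)] Each vertex of a block has at least $11r/16$ edges of each color inside that block.
\end{enumerate}

Let $q$ be a prime. For a labeling $z$ of the edges by elements of $\F_q$, let $z|_v\in\F_q^{2r}$ be its restriction to the edges at $v$. To each vertex $v$ we attach an $(r/2)\times2r$ matrix $A_v$ over $\F_q$, and we call the equations $A_v\,z|_v=0$ the \emph{checks} at $v$.

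\begin{claim}\label{claim:generic}
If $q$ is large enough, the matrices can be chosen so that:
\begin{enumerate}
\item[(a)] any $r/2$ columns of any $A_v$ are linearly independent;
\item[(b)] for every block, any labeling of the edges that are not inside the block extends to a labeling that satisfies all checks at the vertices of the block.
\end{enumerate}
\end{claim}

\begin{proof}
Treat the entries of the matrices as independent variables. Condition (a) asks that finitely many nonzero polynomials do not vanish.

For (b), fix a block. By (G2), each of its left vertices can select $r/2$ of its red edges inside the block, and each of its right vertices can select $r/2$ of its blue edges inside the block. No edge is selected twice. The checks of the block, viewed as equations in the labels of the selected edges, form a square system, and (b) holds if its determinant is nonzero. This determinant is a nonzero polynomial over every field. Indeed, if each $A_v$ is the identity on the edges selected by $v$ and zero elsewhere, then the system is given by a permutation matrix.

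The product of all these polynomials is nonzero and its degree does not depend on $q$. Hence it is nonzero at some point over $\F_q$ when $q$ is large.
\end{proof}

Fix such matrices. Let $C$ be the space of labelings that satisfy all checks, and put
\[
L_{ij}=\{z\in C:\ z|_v=0\text{ for all }v\in T_{ij}\}.
\]
The next two claims are the two properties described in the overview. Let $p=2^{-61}$.

\begin{claim}\label{claim:distance}
If $z\in C\setminus L_{ij}$, then $z|_v\ne0$ for at least $p|V|$ vertices $v\in T_{ij}$.
\end{claim}

\begin{proof}
Let $D=\{v\in T_{ij}:z|_v\ne0\}$, which is nonempty. By Claim~\ref{claim:generic}(a), each $v\in D$ has more than $r/2$ edges with nonzero labels. By (G1), more than $r/4$ of these stay in $T_{ij}$, and so their other ends lie in $D$. Thus $D$ spans at least $|D|r/8$ edges.

Let $U$ be the projection of $D$ to $\{0,1\}^n$, and let $\mu>0$ be its density. By Theorem~\ref{thm:SSE}, the set $D$ spans at most $2r\cdot2^n\mu^{16/15}$ edges. Since $|D|\ge2^n\mu$, we obtain $\mu^{1/15}\ge1/16$. Hence $|D|\ge2^{-60}\cdot2^n=p|V|$.
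\end{proof}

\begin{claim}\label{claim:span}
Every $L_{ij}$ is a proper subspace of $C$. For every five-element set $I\subseteq[n]$, the ten subspaces $L_{ij}$ with $\{i,j\}\subseteq I$ together span $C$.
\end{claim}

\begin{proof}
The set $T_{ij}$ contains a block $V_\sigma$. By (G2), at least $11r|V_\sigma|/16$ edges lie inside this block, while it has only $r|V_\sigma|/2$ checks. So some nonzero codeword is supported on these edges, and it does not lie in $L_{ij}$.

Now fix $I$, and consider the partition of $V$ into its $32$ blocks. Say that a codeword $z$ \emph{lives on} a set of vertices if $z|_v=0$ for all $v$ outside that set. If $z$ lives on $V_\sigma\cup V_\tau$, where possibly $\sigma=\tau$, then $z$ belongs to one of the ten subspaces. Indeed, among five indices there are distinct $i,j$ with $(\sigma_i,\tau_i)=(\sigma_j,\tau_j)$, and then $V_\sigma\cup V_\tau$ is disjoint from $T_{ij}$. It therefore suffices to write an arbitrary $z\in C$ as a sum of such codewords.

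For each unordered pair $\sigma\ne\tau$, define $z^{\sigma\tau}$ as follows. It agrees with $z$ on the edges between $V_\sigma$ and $V_\tau$. On the edges inside $V_\sigma$ and inside $V_\tau$, it is chosen by Claim~\ref{claim:generic}(b) to satisfy the checks of these two blocks. On all other edges it is zero. Then $z^{\sigma\tau}$ is a codeword that lives on $V_\sigma\cup V_\tau$. The codeword $z-\sum z^{\sigma\tau}$ vanishes on all edges between different blocks. Its restriction to the edges inside any one block is therefore a codeword that lives on that block, and it is the sum of these restrictions.
\end{proof}

We can now define the matrix $M_{n,m}$. Its rows are the words $x\in C^m$, its columns are the pairs $(\{i,j\},y)$ with $i\ne j$ and $y\in C^m$, and
\[
M_{n,m}\big(x,(\{i,j\},y)\big)=+1\quad\Longleftrightarrow\quad x-y\in L_{ij}^m.
\]
All other entries are $-1$.

\begin{claim}\label{claim:margin}
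Every $M_{n,m}$ satisfies part (i) of Theorem~\ref{thm:main}.
\end{claim}

\begin{proof}
Write $x|_v=(x_1|_v,\ldots,x_m|_v)$. If the entry at $(x,(\{i,j\},y))$ is $+1$, then $x|_v=y|_v$ for all $v\in T_{ij}$. If it is $-1$, then Claim~\ref{claim:distance}, applied to some $x_t-y_t$, shows that $x|_v\ne y|_v$ for at least $p|V|$ vertices $v\in T_{ij}$.

Take orthonormal vectors $e_0$ and $e_{v,\pi}$, for $v\in V$ and $\pi\in(\F_q^{2r})^m$. Assign to the row and the column the vectors
\[
e_0+\frac1{\sqrt{|V|}}\sum_{v\in V}e_{v,x|_v}
\qquad\text{and}\qquad
-\frac{1-p}2\,e_0+\frac1{\sqrt{|V|}}\sum_{v\in T_{ij}}e_{v,y|_v}.
\]
Their norms are at most $\sqrt2$ and $1$, respectively. Their inner product equals $p/2$ at a $+1$ entry and is at most $-p/2$ at a $-1$ entry. So the margin is at least $p/(2\sqrt2)\ge2^{-63}$.

For the protocol, the public coins choose a uniform vertex $v$ and a uniform function $g:(\F_q^{2r})^m\to\{0,1\}$. Alice sends the bit $g(x|_v)$. Bob rejects if $v\in T_{ij}$ and this bit differs from $g(y|_v)$. He never rejects a $+1$ entry, and he rejects a $-1$ entry with probability at least $p/2$. Repeating the test $4/p$ times brings the error below $1/3$.
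\end{proof}

The following claim completes the proof of Theorem~\ref{thm:main}.

\begin{claim}\label{claim:lower}
For every $d$, there are $n$ and $m'$ such that $M_{n,m'}$ has sign-complexity larger than $d$.
\end{claim}

\begin{proof}
Let $\alpha=\alpha(d)$ and $\eta=\alpha/42$. Take $J=J(d,\eta)$ from Lemma~\ref{lem:cover} and $m=m(d,\eta)$ from Lemma~\ref{lem:inv}. These numbers depend only on $d$. By Ramsey's theorem, choose $n$ so that every $J$-coloring of the pairs in $[n]$ has a monochromatic five-element set. Let $C$ be the code constructed for this $n$. Finally, take $m'$ from Theorem~\ref{thm:GR} for the alphabet $C$, the dimension $m$, and $2^{2^{|C|}}$ colors.

Suppose that a map $F':C^{m'}\to\R^d$ shows that $M_{n,m'}$ has sign-complexity at most $d$. Then $F'$ recognizes every coset of every $L_{ij}^{m'}$. Color each line $\ell$ of $C^{m'}$ by the set $\cH(F'\circ\ell)$. Let $\varphi:C^m\to C^{m'}$ be the embedding given by Theorem~\ref{thm:GR}, and put $F=F'\circ\varphi$. Then $\cH(F\circ\ell)$ is the same set $\cH$ for all lines $\ell$ of $C^m$. Each coordinate of $\varphi(x)-\varphi(y)$ is either zero or some $x_t-y_t$, and every $t$ occurs. Hence
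\[
x-y\in L_{ij}^m\quad\Longleftrightarrow\quad\varphi(x)-\varphi(y)\in L_{ij}^{m'},
\]
and so $F$ recognizes every coset of every $L_{ij}^m$.

Write $E_{ij}=E_{L_{ij}}$. Each $L_{ij}$ is a proper subgroup by Claim~\ref{claim:span}. So Lemma~\ref{lem:inv} gives, for each pair $\{i,j\}$, a function $h_{ij}$ in the convex hull of $\cH$ with
\begin{equation}\label{eq:h}
\|h_{ij}-E_{ij}h_{ij}\|\le\eta\qquad\text{and}\qquad\|h_{ij}-\E h_{ij}\|>\alpha/2.
\end{equation}
By Lemma~\ref{lem:cover}, this convex hull is covered by $J$ balls of radius $\eta$. Color each pair $\{i,j\}$ by a ball that contains $h_{ij}$. By the choice of $n$, there are a five-element set $I$ and a function $h:C\to\R$ such that $\|h-h_{ij}\|\le\eta$ for all ten pairs $\{i,j\}\subseteq I$.

Since $\mathrm{Id}-E_{ij}$ is a contraction, we have $\|h-E_{ij}h\|\le2\eta$ for each of these pairs. By Claim~\ref{claim:span}, the product of the ten projections $E_{ij}$ is $E_C$, which sends $h$ to the constant $\E h$. Applying the projections one at a time, we obtain $\|h-\E h\|\le20\eta$. Thus, for any of the ten pairs,
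\[
\|h_{ij}-\E h_{ij}\|\le21\eta=\alpha/2,
\]
which contradicts~\eqref{eq:h}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
View each $M_{n,m}$ as a bipartite graph whose edges are the $+1$ entries, and let $\cF$ be the hereditary closure of these graphs. By Claim~\ref{claim:margin}, the family $\cF$ has constant cost.

The labels come from the derandomization of~\cite{HWZ22}. For an $N$-vertex graph in $\cF$, a union bound gives $O(\log N)$ choices of $(v,g)$ such that every non-adjacent row and column are rejected by at least one of them. A vertex records its side and its hash bit for each choice. A column also records, for each choice, whether $v\in T_{ij}$. These labels determine adjacency by a rule that does not depend on the graph.

Suppose that $\cF$ were semi-algebraic. Let $F(x)$ be the vector of all monomials of degree at most $k$ in the coordinates of the row $x$. Once a column is fixed, each of the $k$ defining polynomials is a linear form in $F(x)$. This would bound the sign-complexity of all $M_{n,m}$, contrary to Claim~\ref{claim:lower}.
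\end{proof}

\section{Concluding remarks}

The lower bound passes through the Graham--Rothschild theorem, so the sign-rank that we certify grows extremely slowly with the size $N$ of the matrix. The upper bound for constant margin is $O(\log N)$. It would be interesting to know whether total matrices of constant margin can have sign-rank $(\log N)^{\Omega(1)}$.

Theorem~\ref{thm:main} does not characterize the constant-cost families, as asked in~\cite{HH22}, but it limits the form that a characterization can take. A protocol with a bounded number of oracle queries expresses a matrix as a Boolean combination of boundedly many query matrices. So the matrices $M_{n,m}$ cannot be computed with a bounded number of queries to any problem of bounded sign-rank. This covers Equality and, by~\cite{GHIS25}, $k$-Hamming Distance for every fixed $k$.

Finally, it has been conjectured that every constant-cost matrix contains a monochromatic rectangle of constant density~\cite{CLV19,HHH23}. A positive answer to Problem~\ref{prob} would have implied this by~\cite{APPRS05}. Our matrices do contain such rectangles, since their error is one-sided. Theorem~\ref{thm:main} therefore does not decide the conjecture, but it shows that a proof cannot proceed by bounding the sign-rank.

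\end{document}
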